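# Lower Bounds against Constant-depth Proofs of Polynomial Identities

Claude

*Autonomous unpublished manuscript*

## Abstract

An equational proof derives a polynomial identity from the axioms of commutative rings. Hrubeš and Tzameret (CCC'09) left open whether an identity between constant-depth formulas can require super-polynomial proofs at every constant depth. We show that it can, both over $\mathbb Z$ and over $\mathbb F_2$. We construct explicit depth-4 identities of size $\mathrm{poly}(k)$ whose proofs of product-depth $d$ require size $2^{k^{\Omega(1/d)}}$.

The construction resembles an idea of Elbaz, Govindasamy, Lu and Tzameret, who replace extension variables by Lagrange polynomials in circuits that are already present. We interpolate at powers of the axioms of a hard CNF formula, which turns the formula into a true identity of constant depth.

We also show that the same identities have polynomial-size constant-depth proofs over $\mathbb Q$ and over every sufficiently large finite field.

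## 1 Introduction

This work concerns the cost of proving that two shallow algebraic formulas compute the same polynomial. The question matters for two reasons. Short proofs would give a nondeterministic algorithm for polynomial identity testing. In addition, checking such an identity is the step that the Ideal Proof System (IPS) leaves to its verifier.

### 1.1 Proofs of Polynomial Identities

Hrubeš and Tzameret [HT09], following Grigoriev and Hirsch [GH03], studied proofs whose lines are equations between algebraic formulas and whose axioms are the ring laws. These proofs are strong. Over large fields, the standard identities for symmetric polynomials have short constant-depth proofs [HT09]. With circuits of depth $O(\log^2 n)$, so do the determinant identities [HT15].

**Lower bound methods and known results.** The lower bounds of [HT09] restrict the shape of the proof: they apply to one-way proofs and to a class of analytic depth-3 proofs. The survey [PT16] notes the difficulty of going beyond such fragments, and that a nontrivial lower bound might not exist. To our knowledge, no super-polynomial bound was known for unrestricted constant-depth proofs over any ring.

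Over $\mathbb F_2$, constant-depth equational proofs are simulated by $\mathrm{AC}^0[2]$-Frege, where there has been recent progress. Braun [Bra26] proved exponential lower bounds for resolution over parities. Pang [Pan26] recast the method as a Razborov–Smolensky approximation [Raz87, Smo87] whose error is measured by rank. Exponential lower bounds for $\mathrm{AC}^0[p]$-Frege on Tseitin formulas followed in [ELB26].

### 1.2 From Tautologies to Identities

A hard tautology does not directly give a hard identity. A tautology says that a polynomial vanishes on Boolean points. To obtain a formal identity, one must also write down the multipliers of the axioms, and here they must have constant depth. For Tseitin formulas modulo 3, the natural multipliers count modulo 3, which small constant-depth formulas over $\mathbb F_2$ cannot do. A large field would compute them by Ben-Or's interpolation (see [NW97]), but $\mathbb F_2$ has too few points.

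Elbaz, Govindasamy, Lu and Tzameret [EGLT25] met a related problem when translating between circuit equations and CNF formulas in finite fields. They removed all extension variables by substituting Lagrange polynomials in the given circuits. They also observed that Fermat's little theorem makes Boolean indicators cheap. We also use a substitution, to remove an auxiliary *interpolation variable*. The denominator of the interpolation formula then plays the role of the Fermat indicator.

### 1.3 Our Results

#### 1.3.1 Bounds for Constant-depth Proofs

**Theorem 1.1** (Informal; see Theorem 3.9). *There are explicit identities $I_k$ between depth-4 formulas of size $\mathrm{poly}(k)$, true over $\mathbb Z$, such that every proof of $I_k$ of product-depth $d$ over $\mathbb Z$ or $\mathbb F_2$ has size $2^{k^{\Omega(1/d)}}$.*

Proofs may be dag-like and may use arbitrary intermediate formulas. The bound is super-polynomial for $d$ up to a small constant times $\log k/\log\log k$.

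We start from a Nullstellensatz refutation of a Tseitin system. We interpolate the multiplier of each axiom $f$ at the points $1,f,f^2,\dots$, which produces a denominator $f^E W(f)$ with $W(0)=1$. A preliminary substitution makes each axiom appear to the power $E+1$, which pays for $f^E$. Multiplying through by the factors $W(f)$ gives $I_k$. On Boolean points, $I_k$ states that the system is unsatisfiable.

We then show that short constant-depth proofs cannot establish this statement. That step amounts to an $\mathrm{AC}^0[2]$-Frege lower bound for Tseitin formulas, a kind of result due to [ELB26], and we claim no priority for it. We include a full argument for our particular system. It uses the Fourier encoding of [BGIP01], the common multiplier of [Bra26], and the rank reduction step of [Pan26].

#### 1.3.2 Separation by the Ring of Constants

**Theorem 1.2** (Informal; see Theorem 4.2). *The identities $I_k$ have polynomial-size constant-depth proofs over every field with at least $k^{C}$ elements, where $C$ is an absolute constant.*

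Thus passing from $\mathbb Z$ to $\mathbb Q$, or from $\mathbb F_2$ to an extension of degree $O(\log k)$, shortens constant-depth proofs exponentially. We do not obtain lower bounds over $\mathbb Q$ or in odd characteristic.

## 2 Preliminaries

### 2.1 Formulas and Equational Proofs

A *formula* over a commutative ring $\mathbb A$ is a binary tree with gates $+,\times$ and with leaves labelled by variables or elements of $\mathbb A$. Its size is its number of nodes.

A *block* is a maximal connected set of gates with the same label. The *depth* is the largest number of blocks on a path from the root to a leaf, and the *product-depth* counts only $\times$-blocks. If the root of $F$ is $\times$, the *factors* of $F$ are the subformulas entering its top block. Otherwise $F$ is its own only factor.

**Definition 2.1** (Equational proof [HT09]). A proof over $\mathbb A$ is a sequence of equations between formulas. Each is an axiom or follows from earlier equations by a rule. The axioms are:

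- $F=F$, $\ F+0=F$, $\ F\times 0=0$ and $F\times1=F$;
- commutativity and associativity of $+$ and $\times$, and distributivity;
- the equations $a=b+c$ and $a=b\times c$ that hold in $\mathbb A$.

The rules are symmetry, transitivity, and the sum and the product of two equations. The size of a proof is the total size of its formulas. Its depth and product-depth are the maxima over its formulas.

**Fact 2.2.** *Substituting formulas for variables throughout a proof gives a proof. Also, let $F,G$ be constant-depth formulas of size at most $n$ that compute the same polynomial, and suppose each subformula computes a polynomial with at most $n$ monomials. Then $F=G$ has a constant-depth proof of size $\mathrm{poly}(n)$.*

For the second part, expand the subformulas into sums of monomials from the leaves upwards. We call such identities *sparse*.

### 2.2 A Rank Lemma

**Lemma 2.3** (Kernel descent, [Pan26, Section 3], case $p=2$). *Let $A_1,\dots,A_s:U\to U'$ be linear maps between finite-dimensional $\mathbb F_2$-spaces. Suppose that, over the rational function field $\mathbb F_2(\theta_1,\dots,\theta_s)$,*
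$$\ker\textstyle\sum_i\theta_iA_i\ \subseteq\ \ker\sum_i\theta_i^2A_i .$$
*Then some $\mathbb F_2$-linear combination of the $A_i$ has rank at least $\frac12\operatorname{codim}\bigcap_i\ker A_i$.*

### 2.3 Gaussian Matrices

A standard complex Gaussian $g$ satisfies $\Pr[|g|>a]=e^{-a^2}$. Let $\Gamma_n$ denote a sum of $n$ independent copies of $|g|^2$. Then
$$\mathbb E\ln\Gamma_n=\ln n-\tfrac1{2n}+O(n^{-2}),\qquad \operatorname{Var}\ln\Gamma_n=O(1/n),\qquad \mathbb E(\Gamma_n/n)^p\le e^{p^2/n}\quad(p\in\mathbb N).$$

Let $A$ be a $k\times k$ matrix of independent standard complex Gaussians divided by $\sqrt k$. For fixed linearly independent vectors $a,b$,
$$\frac{\|Aa\|^2}{\|a\|^2}\sim\frac{\Gamma_k}{k},\qquad \frac{\|Aa\wedge Ab\|^2}{\|a\wedge b\|^2}\sim\frac{\Gamma_k\Gamma_{k-1}}{k^2},\tag{1}$$
where $\Gamma_k$ and $\Gamma_{k-1}$ are independent and $\|a\wedge b\|^2=\sum_{i<j}|a_ib_j-a_jb_i|^2$. Both facts follow from unitary invariance and Gram–Schmidt orthogonalisation. Matrix norms are operator norms.

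## 3 Lower Bounds for Constant-depth Equational Proofs

### 3.1 Notation for the Flow System

Let $\tau$ be the integer constant of Lemma 3.5, and let $k$ be large. Put
$$L=\tau k,\qquad m=\lceil k^{0.1}\rceil,\qquad R=\lfloor k^{0.01}\rfloor .$$

Take ordered layers $V_0,\dots,V_L$ of $k$ vertices each, followed by a layer $T$ of $m$ vertices. Include every directed edge from one layer to the next, and call the graph $(V,\mathcal E)$. Fix $v_0\in T$, and let $\beta_v$ be $1$ for $v=v_0$ and $0$ otherwise.

At a vertex $v$, list the incident edges $e_1,\dots,e_{\deg v}$. Incoming edges come first, and each of the two groups is sorted by the other endpoint. Let $\varepsilon_i=1$ if $e_i$ is incoming and $\varepsilon_i=-1$ otherwise.

The *flow system* has unknowns $z_e$ and $z_{v,i}$ in $\mathbb Z_3$. For each $v$ its equations are
$$\varepsilon_iz_{e_i}+z_{v,i-1}-z_{v,i}=0\quad(1\le i\le\deg v),\qquad\qquad z_{v,\deg v}=\beta_v ,$$
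where $z_{v,0}$ stands for $0$. We call the last one a *closing equation*. Every unknown occurs once with coefficient $1$ and once with coefficient $-1$, so the equations sum to $0=1$.

Give each unknown $z$ three unary bits $x_{z,0},x_{z,1},x_{z,2}$. The *flow axioms* are the following polynomials:

- $x(1-x)$ for each bit $x$;
- $\prod_a(1-x_{z,a})$, and $x_{z,a}x_{z,a'}$ for $a\ne a'$;
- for each equation and each assignment to its unknowns that violates it, the product of the corresponding bits.

Each flow axiom is a product of at most three literals $x$ or $1-x$.

### 3.2 Hard Instance: The Interpolated Flow Identity

Let $t$ be a new variable. A *local product* is a product of $\mathrm{poly}(k)$ polynomials in $\mathbb Z[\bar x,t]$, each of size $O(1)$. The next lemma is the roots-of-unity refutation of Tseitin formulas (see [GH03]), with $t$ in place of the root.

**Lemma 3.1.** *There are flow axioms $f_1,\dots,f_r$, with repetitions allowed, and local products $G_1,\dots,G_r,G'_1,\dots,G'_{r'}$, such that $r,r'\le\mathrm{poly}(k)$ and*
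$$1-t=\sum_{j}f_jG_j+(t^3-1)\sum_jG'_j .\tag{2}$$

*Proof.* Let $Y_z=x_{z,0}+tx_{z,1}+t^2x_{z,2}$. Let $b_j$ be the right-hand side of the $j$th equation. Let $P_j$ be the product of $Y_z$ over its unknowns with coefficient $1$, and of $Y_z^2$ over those with coefficient $-1$. Then $\prod_jP_j=\prod_zY_z^3$ and $\prod_jt^{b_j}=t$. Telescoping both products gives
$$1-t=\sum_j(P_j-t^{b_j})\prod_{i<j}P_i\prod_{i>j}t^{b_i}\;-\;\sum_z(Y_z^3-1)\prod_{z'<z}Y_{z'}^3 .$$

Let $Q$ be one of the differences $P_j-t^{b_j}$ or $Y_z^3-1$. It involves at most nine bits. Modulo the axioms $x(1-x)$, it equals $\sum_\alpha Q(\alpha,t)\,\mathbf 1_\alpha$, where $\mathbf 1_\alpha$ is the product of literals that indicates the Boolean assignment $\alpha$.

If all flow axioms in these bits vanish at $\alpha$, then $t^3-1$ divides $Q(\alpha,t)$. Otherwise one of those axioms divides $\mathbf 1_\alpha$. So $Q$ is a combination of flow axioms and $t^3-1$ with multipliers of size $O(1)$. Substituting these combinations gives (2). ∎

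Let $N$ be three more than the largest $t$-degree of these local products. Let $\Phi$ be the linear map with $\Phi(t^a)=1$ if $3\mid a$ and $\Phi(t^a)=0$ otherwise. We extend it $\mathbb Z[\bar x]$-linearly. It vanishes on multiples of $t^3-1$. Put
$$E=\binom{N+1}{3},\qquad W(y)=\prod_{0\le i<j\le N}(1-y^{j-i}).$$

**Lemma 3.2.** *There are $c_0,\dots,c_N\in\mathbb Z[y]$, computable in time $\mathrm{poly}(N)$, such that every $G$ of $t$-degree at most $N$ satisfies*
$$\sum_{i=0}^Nc_i(y)\,G(y^i)=y^E\,W(y)\,\Phi(G).$$

*Proof.* It suffices to treat $G=t^a$ for $0\le a\le N$. This is a linear system for the $c_i$. Its matrix $(y^{ia})$ is Vandermonde, with determinant $\pm y^EW(y)$. Apply Cramer's rule. ∎

To supply the factor $y^E$ we use a modulus-amplifying polynomial, as in [BT94]:
$$\varphi(x)=\sum_{i=E+1}^{2E+1}\binom{2E+1}{i}x^i(1-x)^{2E+1-i}.$$
Here $x^{E+1}$ divides $\varphi$, and $(1-x)^{E+1}$ divides $1-\varphi$. Write $G^\varphi$ for the result of replacing every bit $x$ in $G$ by $\varphi(x)$. Since $f_j$ is a product of literals,
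$$f_j^\varphi=f_j^{E+1}f_j^*$$
for an integer polynomial $f_j^*$ in the variables of $f_j$.

Our hard instance $I_k$ is the equation
$$\prod_{l=1}^rW(f_l)\;=\;\sum_{j=1}^r\sum_{i=0}^N\Big(f_jf_j^*\,c_i(f_j)\Big)\cdot G_j^\varphi\big(f_j^{\,i}\big)\cdot\prod_{l\ne j}W(f_l),\tag{3}$$
where $G_j^\varphi(f_j^{\,i})$ means that $f_j^{\,i}$ is substituted for $t$.

**Comment** (computing $I_k$ in depth 4). Each $W(f_l)$, each $f_jf_j^*c_i(f_j)$, and each factor of $G_j^\varphi(f_j^{\,i})$ has $O(1)$ variables and degree $\mathrm{poly}(k)$. We write each as a sum of monomials. Both sides of (3) then have depth at most 4 and size $\mathrm{poly}(k)$. They can be written down, with coefficients in binary, in time $\mathrm{poly}(k)$.

**Proposition 3.3.** *$I_k$ is a true identity in $\mathbb Z[\bar x]$.*

*Proof.* Apply $\Phi$ to (2) and substitute $\varphi(x)$ for each bit $x$. This gives
$$1=\sum_jf_jf_j^*\cdot f_j^E\,\Phi(G_j^\varphi).$$
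Multiply by $\prod_lW(f_l)$, and apply Lemma 3.2 to the $j$th term with $y=f_j$. ∎

### 3.3 Stability Bound

Let $\mathcal G=\mathbb Z_3^{\mathcal E}$. For $\lambda\in\mathbb Z_3^V$, define $\delta\lambda\in\mathcal G$ by $(\delta\lambda)_e=\lambda(\mathrm{head}\ e)-\lambda(\mathrm{tail}\ e)$.

Attach a vector to each unknown by setting $s(z_e)=\mathbf 1_e$ and $s(z_{v,i})=\sum_{j\le i}\varepsilon_j\mathbf 1_{e_j}$. Note that $s(z_{v,\deg v})=\delta\mathbf 1_v$. Let $B_i\subseteq\mathcal G$ be the set of sums of at most $i$ vectors $\pm s(z)$.

A *frame* is a map $\pi:\mathcal G\to\mathbb Z_3^T/\langle\mathbf 1\rangle$ satisfying
$$\pi(\xi+\delta\lambda)=\pi(\xi)+\lambda|_T .$$
The *weight* of a class in $\mathbb Z_3^T/\langle\mathbf 1\rangle$ is the least number of nonzero entries in a representative. Call $\xi$ *stable* if $\pi(\xi+s)-\pi(\xi)$ has weight less than $m/6$ for every $s\in B_R$.

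**Theorem 3.4.** *For all large $k$ there is a frame for which at least half of $\mathcal G$ is stable.*

We use the classical fact that a long product of random matrices is close to rank one (see [New86]), and we prove the estimates we need.

Choose independent standard complex Gaussians $g_e$, and let $\zeta=e^{2\pi i/3}$. For $\xi\in\mathcal G$ and $1\le j\le L$, let $M_j(\xi)$ be the $V_j\times V_{j-1}$ matrix with entries $g_e\zeta^{\xi_e}/\sqrt k$. Let $H(\xi)$ be the $T\times V_L$ matrix with entries $g_e\zeta^{\xi_e}$. Put $M(\xi)=M_L(\xi)\cdots M_1(\xi)$. We omit the argument when $\xi=0$.

**Lemma 3.5.** *There are constants $\tau\in\mathbb N$ and $c>0$ such that, for large $k$, with probability at least $0.9$ the two largest singular values of $M$ satisfy $\sigma_1\ge c\sqrt k$ and $\sigma_2\le\sigma_1/2$.*

*Proof.* Let $S_1=\sum_i\sigma_i^2$ and $S_2=\sum_{i<j}\sigma_i^2\sigma_j^2$. Take standard Gaussian vectors $a,b$, independent of each other and of $M$.

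By (1), the logarithms of $\|Ma\|^2/\|a\|^2$ and $\|Ma\wedge Mb\|^2/\|a\wedge b\|^2$ are sums of $L$ independent terms. Their means are $-\tau/2+o(1)$ and $-2\tau+o(1)$, and their variances are $O(\tau)$. Also $\|a\|^2/k$ and $\|b\|^2/k$ tend to $1$ in probability. By Chebyshev's inequality there is an absolute constant $C$ such that, with probability at least $0.98$,
$$\|Ma\|^2\ge k\,e^{-\tau/2-C\sqrt\tau},\qquad \|Ma\wedge Mb\|^2\le k^2e^{-2\tau+C\sqrt\tau}.$$

Now fix $M$. By Markov's inequality, $\|Ma\|^2\le100S_1$ with probability at least $0.99$. In a basis of right singular vectors,
$$\|Ma\wedge Mb\|^2=\sum_{i<j}\sigma_i^2\sigma_j^2Z_{ij},\qquad Z_{ij}=|a_ib_j-a_jb_i|^2 .$$
Choose an absolute constant $\eta>0$ with $\Pr[Z_{ij}<\eta]\le0.005$. With probability at least $0.99$, the pairs with $Z_{ij}<\eta$ carry at most half of the total weight $S_2$. In that case $\|Ma\wedge Mb\|^2\ge\eta S_2/2$.

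So, with probability at least $0.96$,
$$S_1\ge \tfrac{k}{100}e^{-\tau/2-C\sqrt\tau}\qquad\text{and}\qquad S_2/S_1^2=O\big(e^{-\tau+3C\sqrt\tau}\big).$$
Fix $\tau$ so that the last ratio is at most $0.01$. Since $S_1^2\le\sigma_1^2S_1+2S_2$, we get $\sigma_1^2\ge0.98S_1$. Both claims follow. ∎

**Lemma 3.6.** *With probability $1-o(1)$, every $s\in B_R$ satisfies $\|M(s)-M\|\le200R^5$.*

*Proof.* A *row piece* of $M_j$ is one of its rows with the entries outside some interval set to zero. Column pieces are defined in the same way. For $0\le i<j\le L+1$, write $M_{(i,j)}=M_{j-1}\cdots M_{i+1}$.

*Estimates for the unperturbed matrices.* Let $a$ range over coordinate vectors and column pieces of $M_i$, and let $b$ range over row pieces of $M_j$. With probability $1-o(1)$, for all such choices with $i<j$,
$$\|M_{(i,j)}a\|\le R,\qquad \|bM_{(0,j)}\|\le R,\qquad |bM_{(i,j)}a|\le R^2/\sqrt k .\tag{4}$$
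The first bound includes $j=L+1$.

Indeed, by (1), the $2p$th moments of the first two quantities are at most $e^{p^2\tau}$. There are $O(k^5)$ of them, so Markov's inequality with $p=300$ suffices. Given $M_1,\dots,M_{j-1}$ satisfying the first bound, the third expression is Gaussian with variance at most $R^2/k$. It violates (4) with probability at most $e^{-R^2}$, and there are polynomially many cases.

*The shape of the perturbation.* Fix $s\in B_R$, and write $M_j'=M_j(s)$. View $s$ as an array indexed by the entries of $M_1,\dots,M_L,H$. It is a sum of at most $R$ arrays that are constant on an interval of one row and zero elsewhere, and at most $R$ such arrays for columns. Call these rows and columns *marked*.

Cut every row at the ends of the row intervals and on both sides of each marked column. This gives at most $5R$ intervals, and $s$ is constant on each. Cut the columns in the same way. We obtain two decompositions.

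1. Every row of $M'_j$ is a combination of at most $5R$ row pieces of $M_j$, with coefficients of modulus $1$.
2. The differences $M_i'-M_i$ are sums of rank-one terms $\kappa\,ab$ with $|\kappa|\le2$, and there are at most $10R^2$ terms over all $i$. In each term, either $a$ is a coordinate vector and $b$ is a row piece of $M_i$, or $a$ is a column piece of $M_i$ and $b$ is a coordinate row vector.

For the second decomposition, first take the marked rows and then the remaining entries of the marked columns.

*Induction over the layers.* We claim that $\|bM'_{(0,j)}\|$ is at most $2R$ when $b$ is a row piece of $M_j$, and at most $10R^2$ when $b$ is a coordinate row vector. The second bound is trivial for $j=1$. For $j>1$ it follows from item 1 and the first bound for $j-1$. For the first bound, use
$$M'_{(0,j)}-M_{(0,j)}=\sum_{1\le i<j}M_{(i,j)}\,(M'_i-M_i)\,M'_{(0,i)} .\tag{5}$$
By item 2, (4) and the induction hypothesis,
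$$\|bM'_{(0,j)}\|\le R+10R^2\cdot2\cdot\frac{R^2}{\sqrt k}\cdot10R^2\le2R .$$

Finally, (5) with $j=L+1$ gives $\|M(s)-M\|\le10R^2\cdot2\cdot R\cdot10R^2$. ∎

*Proof of Theorem 3.4.* Let $w$ be a unit top left singular vector of $M(\xi)$. Put
$$u=H(\xi)w,\qquad \gamma(u)=\sum_{v\in T}(u_v/|u_v|)^3 .$$
Almost surely, for all of the finitely many $\xi$, the top singular value is simple, every $u_v$ is nonzero, and $\gamma(u)\ne0$.

Multiply $w$ by a unit scalar so that $\gamma(u)>0$. This determines $u$ up to a power of $\zeta$. Let $\pi(\xi)$ be the class of the vector that records, for each $v$, which of the three consecutive sectors bounded by $1,\zeta,\zeta^2$ contains $u_v$. The sectors are taken half-open.

Let $D_j$ be the diagonal matrix with entries $\zeta^{\lambda(v)}$ on layer $j$. Adding $\delta\lambda$ to $\xi$ replaces $M(\xi)$ by $D_LM(\xi)D_0^{-1}$ and $H(\xi)$ by $D_{L+1}H(\xi)D_L^{-1}$. Hence it replaces $u$ by $D_{L+1}u$ and leaves $\gamma(u)$ unchanged. So $\pi$ is a frame.

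For each fixed $\xi$, the variables $g_e\zeta^{\xi_e}$ are again independent standard Gaussians. By averaging, it suffices to show that $\xi=0$ is stable with probability at least $0.9-o(1)$.

*The singular vector moves little.* Fix $M_1,\dots,M_L$ satisfying Lemmas 3.5 and 3.6, and fix any unit top left singular vector $w$ of $M$. The line through $w$ is uniformly distributed, so at a cost of $o(1)$ we may assume $\|w\|_\infty\le k^{-0.44}$.

For $s\in B_R$, let $w'$ be a unit top left singular vector of $M'=M(s)$, with singular value $\sigma_1'$. By the two lemmas, $\sigma'_1=(1+o(1))\sigma_1$ and $\|M'M'^*-MM^*\|=O(k^{-0.45})\sigma_1^2$. Let $w'_\perp$ be the component of $w'$ orthogonal to $w$. Projecting the equation $M'M'^*w'=\sigma_1'^2w'$ onto $w^\perp$ gives
$$(\sigma_1'^2-\sigma_2^2)\,\|w'_\perp\|=O(k^{-0.45})\,\sigma_1^2 .$$
After multiplying $w'$ by a unit scalar, we therefore have $\|w'-w\|\le k^{-0.44}$.

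*Most coordinates of $u$ move little.* Now choose $H$, and let $u=Hw$ and $u'=H(s)w'$. The $u_v$ are independent standard Gaussians. With probability $1-o(1)$, all of the following hold.

- Every entry of $H$ has modulus at most $\ln k$.
- Every $|u_v|$ is at least $k^{-0.1}$. Each fails with probability at most $k^{-0.2}$.
- For all $s\in B_R$ we have $\|H(w'-w)\|_\infty\le k^{-0.4}$. Each coordinate fails with probability at most $\exp(-k^{0.08})$, and $|B_R|\le\exp(O(R\ln k))$.
- We have $|\gamma(u)|\ge k^{0.04}$, by the central limit theorem, since $k^{0.04}=o(\sqrt m)$.
- Every arc of length $0.01$ contains at most $0.01m$ of the points $u_v/|u_v|$, by the Glivenko–Cantelli theorem.

Fix $s$, and let $v$ be an unmarked row of $H$. In that row, $H(s)$ and $H$ differ in at most $R$ entries. Hence
$$|u'_v-u_v|\le k^{-0.4}+2R\ln k\cdot\|w'\|_\infty\le2k^{-0.4},$$
and the argument of $u_v$ changes by $O(k^{-0.3})$.

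At most $R$ rows are marked, so $|\gamma(u')-\gamma(u)|\le2R+O(mk^{-0.3})\le3R$. Thus the argument of $\gamma$ changes by $O(k^{-0.03})$. We can therefore normalise $u$ and $u'$ so that the argument of each unmarked coordinate changes by $o(1)$.

Such a coordinate changes sector only if it lies in one of three arcs of length $0.01$. So $\pi(s)-\pi(0)$ has weight at most $R+0.03m<m/6$. ∎

### 3.4 A Truncated Module

The frame lets polynomials of degree at most $R$ act on a large space as though the flow system had solutions.

**Lemma 3.7.** *There are nonzero finite-dimensional $\mathbb F_2$-spaces $\mathcal N_0\subseteq\dots\subseteq\mathcal N_R$ with $\dim\mathcal N_R\le2\dim\mathcal N_0$. There is also a bilinear product $f\cdot h\in\mathcal N_{i+j}$, defined for $f\in\mathbb F_2[\bar x]$ of degree at most $i$ and $h\in\mathcal N_j$ whenever $i+j\le R$. Within this degree range:*

1. *$1\cdot h=h$ and $f\cdot(g\cdot h)=(fg)\cdot h$;*
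2. *polynomials that agree on Boolean points act identically;*
3. *every flow axiom acts as zero.*

*Proof.* Fix a frame from Theorem 3.4. Let $\mathcal A_j\subseteq\mathcal G/\delta\mathbb Z_3^V$ consist of the classes of $\xi+s$ with $\xi$ stable and $s\in B_j$. Let $\mathcal N_j$ be the $\mathbb F_4$-space with basis $\langle\eta\rangle$, $\eta\in\mathcal A_j$, viewed over $\mathbb F_2$. Stability depends only on the class of $\xi$, so the dimension bound holds.

Let $\eta\in\mathcal A_j$ and $s\in B_i$ with $i+j\le R$. The difference $\pi(\xi+s)-\pi(\xi)$ is the same for all $\xi\in\eta$. Comparing both terms with a stable point shows that it has a representative with fewer than $m/3$ nonzero entries. This representative is unique. Let $c(\eta,s)\in\mathbb Z_3$ be its entry at $v_0$.

For $s'\in B_{i'}$ with $i+i'+j\le R$, we have
$$c(\eta,s+s')=c(\eta,s)+c(\eta+s,s').\tag{6}$$
Indeed, the three representatives satisfy this relation up to a constant vector. They have a common zero coordinate, so the constant is $0$.

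Let $\omega$ generate $\mathbb F_4^*$. Let the element $[s]$ of the group algebra $\mathbb F_4[\mathcal G]$ act by
$$[s]\cdot\langle\eta\rangle=\omega^{c(\eta,s)}\langle\eta+s\rangle .$$
As in [EGLT25], replace each unary bit by a Lagrange polynomial. That is, let $\psi:\mathbb F_2[\bar x]\to\mathbb F_4[\mathcal G]$ be the ring homomorphism with
$$\psi(x_{z,a})=1+\omega^{-a}[s(z)]+\omega^{a}[-s(z)].$$
If $\deg f\le i$, then $\psi(f)$ is supported on $B_i$. Define $f\cdot h=\psi(f)\cdot h$. Property 1 follows from (6).

Since $|\mathcal G|$ is odd, the characters $[s]\mapsto\omega^{\langle\chi,s\rangle}$, for $\chi\in\mathcal G$, separate the elements of $\mathbb F_4[\mathcal G]$. Such a character sends $\psi(x_{z,a})$ to $1$ if $\langle\chi,s(z)\rangle=a$, and to $0$ otherwise. This is a Boolean assignment, which proves property 2.

The values $z=\langle\chi,s(z)\rangle$ satisfy all equations other than the closing ones. So $\psi$ annihilates every flow axiom except those of the form $x_{z,a}$ with $z=z_{v,\deg v}$ and $a\ne\beta_v$.

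For these remaining axioms, $s(z)=\delta\mathbf 1_v$. Hence $\eta\pm s(z)=\eta$ and $c(\eta,\pm s(z))=\pm\beta_v$. So $x_{z,a}$ acts as $1+\omega^{\beta_v-a}+\omega^{a-\beta_v}=0$. ∎

### 3.5 Rank Bound

We now approximate large products. The single step in the following proof is Pang's [Pan26]. We iterate it over several levels of the module.

**Lemma 3.8.** *Let $J,e\ge1$ be integers with $6J^2e\le R$, and let $g_1,\dots,g_s\in\mathbb F_2[\bar x]$ have degree at most $e$. There is a product $P$ of at most $3J^2$ polynomials $1+q$, each with $q\in\operatorname{span}\{g_1,\dots,g_s\}$, such that*
$$\{h\in\mathcal N_0:\ Pg_\alpha\cdot h=0\text{ for all }\alpha\}$$
*has codimension at most $2^{-J}\dim\mathcal N_R$ in $\mathcal N_0$.*

*Proof.* For such a product $P$ and $0\le j\le J$, let $Z_P(j)$ be the common kernel of the $Pg_\alpha$ on $\mathcal N_{je}$. Let $\rho_P(j)$ be its codimension in $\mathcal N_{je}$. This number is nondecreasing in $j$, and it cannot increase when $P$ gains a factor. All degrees below are at most $(3J^2+J+2)e\le R$.

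*Claim.* For $1\le j\le J$, there is $q\in\operatorname{span}\{g_i\}$ with
$$\rho_{P(1+q)}(j)\le\rho_P(j)-\tfrac12\rho_P(j-1).$$

To prove it, define $A_ih=(Pg_\alpha g_i\cdot h)_\alpha$ on $\mathcal N_{(j-1)e}$. The common kernel of the $A_i$ is $Z_P(j-1)$, because $Pg_i^2$ acts as $Pg_i$.

Extend scalars to $\mathbb F_2(\theta_1,\dots,\theta_s)$, and put $q_\theta=\sum_i\theta_ig_i$. If $Pg_\alpha q_\theta\cdot h=0$, then $Pg_\alpha q_\theta^2\cdot h=0$. Moreover $q_\theta^2=\sum_i\theta_i^2g_i^2$ acts as $\sum_i\theta_i^2g_i$. So Lemma 2.3 applies. It gives $q$ such that $h\mapsto(Pg_\alpha q\cdot h)_\alpha$ has rank at least $\rho_P(j-1)/2$.

This rank is the dimension of $q\cdot\mathcal N_{(j-1)e}$ modulo $Z_P(j)$. Both of these spaces lie in $Z_{P(1+q)}(j)$, since $(1+q)q$ vanishes on Boolean points. The claim follows.

Now let $n=\dim\mathcal N_R$, and start with $P=1$. While $\rho_P(0)>2^{-J}n$, some $j$ satisfies $\rho_P(j)\le2\rho_P(j-1)$, since otherwise $\rho_P(J)>n$. Apply the claim at this $j$. It multiplies $\rho_P(j)$ by at most $3/4$.

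Once any $j$ has been used $3J$ times, we have $\rho_P(0)\le\rho_P(j)\le(3/4)^{3J}n<2^{-J}n$. So the process stops within $3J^2$ steps. ∎

### 3.6 Proof Size Lower Bound

**Theorem 3.9.** *Let $\mathbb A$ be a commutative ring with a homomorphism onto $\mathbb F_2$, such as $\mathbb Z$ or $\mathbb F_2$. For all large $k$ and all $d$, a proof of $I_k$ over $\mathbb A$ of product-depth $d$ and size $S$ satisfies*
$$\log_2S\ \ge\ \tfrac15\,k^{1/(200d)}-3 .$$

*Proof.* Let $J=\lceil\log_2S\rceil+2$ and $D=(3J^2)^d$. We show that $4D>R$. Since $R\ge k^{0.01}/2$, this implies $J\ge k^{1/(200d)}/5$, as required.

Suppose instead that $4D\le R$. Map all constants in the proof to $\mathbb F_2$, and set to $0$ every variable that is not a unary bit.

*Approximating the formulas.* Assign a polynomial $\tilde F$ to every subformula $F$ of the proof, by induction.

- For a leaf, $\tilde F$ is its label.
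- For $F=A+B$, put $\tilde F=\tilde A+\tilde B$.
- For a product $F$, let $\tilde F$ be the polynomial $P$ that Lemma 3.8 gives for the polynomials $1+\tilde C$, where $C$ ranges over the factors of $F$.

A formula of product-depth $i$ receives a polynomial of degree at most $(3J^2)^i\le D$, so the lemma applies each time.

There are at most $S$ products, and $S\,2^{-J}\dim\mathcal N_R<\dim\mathcal N_0$. So some nonzero $h\in\mathcal N_0$ lies in all the subspaces given by the lemma. For polynomials of degree at most $R$, write $f\equiv g$ if $f\cdot h=g\cdot h$. This relation is preserved by addition, and by multiplication within degree $R$. Every polynomial below has degree at most $4D$.

*Products are respected.* Every subformula $F$ has two properties.

(a) $\tilde F(1+\tilde C)\equiv0$ for each factor $C$ of $F$.

(b) $1+\tilde F=\sum_CU_C(1+\tilde C)$, where $C$ ranges over the factors of $F$ and $\deg U_C\le D$.

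For a product, (a) holds by the choice of $h$, and (b) follows by telescoping $\prod(1+q)$. For any other formula, (a) is Lemma 3.7(2) and (b) is trivial.

Let $F=A\times B$. Its factors are those of $A$ together with those of $B$. Property (a) for $F$ and property (b) for $A$ and $B$ give $\tilde F(1+\tilde A)\equiv0$ and $\tilde F(1+\tilde B)\equiv0$. Property (a) for $A$ and $B$ and property (b) for $F$ give $\tilde A\tilde B(1+\tilde F)\equiv0$. Therefore
$$\tilde F\equiv\tilde F\tilde A\tilde B\equiv\tilde A\tilde B .\tag{7}$$

By (7), the two sides of each axiom of Definition 2.1 reduce to the same polynomial, and each rule preserves $\equiv$. Hence every line $F=G$ of the proof satisfies $\tilde F\equiv\tilde G$.

*The last line.* Suppose a subformula $F$ involves at most three variables. By induction using (7) and Lemma 3.7(2), $\tilde F$ is equivalent to the multilinearisation of the polynomial that $F$ computes.

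A multiple of a flow axiom $f$, in the variables of $f$, agrees on Boolean points with $fg$ for some $g$ of degree at most $3$. Its multilinearisation is therefore equivalent to $0$.

It follows that each subformula $f_jf_j^*c_i(f_j)$ in (3) receives a polynomial equivalent to $0$. Since $W(0)=1$, each $W(f_l)$ receives a polynomial equivalent to $1$. By (7), the left-hand side of (3) is equivalent to $1$ and the right-hand side is equivalent to $0$. Thus $h=0$, a contradiction. ∎

**Comment** (Boolean reasoning does not help). The axioms $F\times F=F$ also preserve $\equiv$. The bound therefore holds even if the proof may use them.

## 4 Upper Bounds for Constant-depth Equational Proofs

In this section, *short* means of size $\mathrm{poly}(k)$ and of depth bounded by an absolute constant.

### 4.1 Interpolation inside a Proof

**Lemma 4.1.** *Let $G$ be a local product of $t$-degree $n$. Let $u_a,y_a$ be $\mathrm{poly}(k)$ many polynomials of degree $\mathrm{poly}(k)$ in a common set of $O(1)$ bits. Suppose that $\sum_au_ay_a^b=0$ for $0\le b\le n$. Then $\sum_au_aG^\varphi(y_a)=0$ has a short proof.*

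*Proof.* Let $Q_i$ be the product of the first $i$ factors of $G^\varphi$, and let $n_i$ be the sum of their $t$-degrees. By induction on $i$ we derive
$$\sum_au_a\,y_a^b\,Q_i(y_a)=0\qquad(0\le b\le n-n_i).$$
For $i=0$ these identities are sparse.

Write the next factor as $\sum_{b'}h_{b'}t^{b'}$. To obtain the equation for $(i+1,b)$, multiply the equation for $(i,b+b')$ by $h_{b'}$ and sum over $b'$. The rearrangement needed is sparse once each $Q_i(y_a)$ is treated as a variable, so Fact 2.2 applies. There are polynomially many pairs $(i,b)$. ∎

### 4.2 Separation

**Theorem 4.2.** *Over every field with more than $N=\mathrm{poly}(k)$ elements, $I_k$ has a short proof. Over $\mathbb Z$ and over $\mathbb F_2$, its proofs of any fixed depth have size $2^{k^{\Omega(1)}}$.*

*Proof.* The second statement is Theorem 3.9.

For the first, choose distinct field elements $\alpha_0,\dots,\alpha_N$, and weights $\mu_a$ with $\sum_a\mu_a\alpha_a^b=\Phi(t^b)$ for $0\le b\le N$. By Lemma 3.2, we may apply Lemma 4.1 to the points $f_j^{\,i}$ and $\alpha_a$ together. This gives short proofs of
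$$\sum_ic_i(f_j)\,G_j^\varphi(f_j^{\,i})=f_j^E\,W(f_j)\sum_a\mu_aG_j^\varphi(\alpha_a).$$
Using these equations and Fact 2.2, the right-hand side of (3) is provably equal to
$$\prod_lW(f_l)\cdot\sum_a\mu_a\sum_jf_j^\varphi\,G_j^\varphi(\alpha_a).\tag{8}$$

Identity (2) also has a short proof. The equation $\prod_jP_j=\prod_zY_z^3$ is a reordering of factors. Each telescoping step and each local expansion is sparse once the long products are treated as variables.

Substitute $\varphi(x)$ for each bit $x$, and $\alpha_a$ for $t$, in that proof. The inner sum in (8) becomes
$$1-\alpha_a-(\alpha_a^3-1)\sum_jG_j'^{\varphi}(\alpha_a).$$
We have $\sum_a\mu_a(1-\alpha_a)=\Phi(1-t)=1$. We also have $\sum_a\mu_a(\alpha_a^3-1)\alpha_a^b=0$ for $b\le N-3$, so Lemma 4.1 proves that the remaining terms sum to $0$. Hence (8) is provably equal to $\prod_lW(f_l)$, the left-hand side of (3). ∎
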